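\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mR}{\mathbb R}
\newcommand{\mT}{\mathbb T}
\newcommand{\mD}{\mathbb D}
\newcommand{\mM}{\mathbb M}
\newcommand{\mE}{\mathbb E}
\newcommand{\bC}{\mathbf C}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dif}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
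\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\dn}[1]{[\![#1]\!]}

\begin{document}

\title[Stable-driven SDE in the full subcritical regime]{SDE driven by multiplicative cylindrical $\alpha$-stable noise with Gaussian drift: the full subcritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $\alpha\in(1,2)$, we consider the equation
$$
\dif X_t=b(X_t)\dif t+\sigma(X_{t-})\dif L_t\quad\text{in }\mR^d,
$$
where $L$ is a non-degenerate symmetric $\alpha$-stable process, possibly cylindrical, and $\sigma$ is Lipschitz and uniformly elliptic. The drift $b$ is a realization of a periodic stationary Gaussian field of regularity $-\beta$ with even covariance. For $d\ge2$ and every $\beta<\alpha-1$, which is the whole subcritical range, we prove that almost surely the equation is weakly well-posed from every starting point. Its solution is the limit of the mollified equations. We need no condition on $\Div b$ and no renormalization. Without a condition on $\Div b$, earlier results required $\beta<\frac{\alpha-1}2$ for multiplicative noise and $\beta<\frac{2(\alpha-1)}3$ for additive noise. The proof rests on a deterministic theory of rough drifts of arbitrary order, which also gives stability and gradient estimates.
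\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We start from the Brownian equation
$$
\dif X_t=b(X_t)\dif t+\sigma(X_t)\dif W_t,
$$
with $b$ in the Besov space $\bC^{-\beta}$. When $\beta<\frac12$, the product $b\cdot\nabla u$ in the Kolmogorov equation has a classical meaning, and the equation is weakly well-posed \cite{FIR17,ZZ18}. For $\beta\in[\frac12,\frac23)$ and $\sigma=\mathbb I$, Delarue and Diel \cite{DD16} and Cannizzaro and Chouk \cite{CC18} solved it after supplying $b$ with additional data. Such data can be constructed when $b$ is a suitable Gaussian field. Scaling would allow any $\beta<1$. The results of \cite{HZ23,GP24,CHZ26} reach or pass that exponent, but they rely on a control of $\Div b$.

Now fix $\alpha\in(1,2)$, and consider
\begin{equation}\label{SDE}
\dif X_t=b(X_t)\dif t+\sigma(X_{t-})\dif L_t .
\end{equation}
The following two conditions are in force throughout.

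\medskip\noindent
{\bf (ND)} $L$ is a symmetric $\alpha$-stable process in $\mR^d$ whose L\'evy measure is not carried by a hyperplane.

\medskip\noindent
{\bf (H$^\sigma$)} For some $c_0>1$, we have $\|\nabla\sigma\|_\infty\le c_0$, and $\sigma$ takes values in
$$
\mM:=\{A\in\mR^{d\times d}:\ c_0^{-1}|\xi|\le|A\xi|\le c_0|\xi|\ \text{ for all }\xi\in\mR^d\}.
$$

Condition {\bf (ND)} covers the isotropic process. It also covers the cylindrical process, whose coordinates are independent and whose jumps lie on the axes.

Hao and Wu \cite{HW23} asked for which $\beta$ equation \eqref{SDE} is weakly well-posed. They proved well-posedness for $\beta<\frac{\alpha-1}2$, and for $\beta<\alpha-1$ under the further condition $\Div b\in\bC^{-\beta}$. That condition gives the gradient part of $b$ one extra derivative, and a typical field of regularity $-\beta$ does not satisfy it. We show that for a typical field it can be dropped.

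\subsection{Main results}

We take the drift to be a random field with law $\bP$, and solve \eqref{SDE} for a fixed realization.

\medskip\noindent
{\bf (H$^b_\beta$)} $b$ is a centered Gaussian, $\mathbb Z^d$-periodic, $\mR^d$-valued distribution with
$$
\bE[b(x)\otimes b(y)]=\sum_{\xi\in\mathbb Z^d}\widehat C(\xi)\,\mathrm e^{2\pi\mathrm i\xi\cdot(x-y)},\qquad
\widehat C(-\xi)=\widehat C(\xi),\qquad |\widehat C(\xi)|\lesssim(1+|\xi|)^{2\beta-d}.
$$

Such a field lies almost surely in $\bC^{-\beta'}$ for all $\beta'>\beta$, and in general it is no better. Examples are fractional Gaussian fields with independent components, their gradient parts, and their divergence-free parts.

Let $\phi\in C_c^\infty(\mR^d)$ be an even probability density, and put
$$
\phi_m:=2^{md}\phi(2^m\cdot),\qquad b_m:=b*\phi_m,\qquad m\ge0 .
$$
We write $X^m$ for the strong solution of \eqref{SDE} with drift $b_m$, and $U^m_t$ for its semigroup.

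Let $P^A_t$ be the semigroup of $AL_t$, for $A\in\mM$. For smooth vector fields $b^1,\dots,b^n$, define an operator from vector fields to functions by
\begin{equation}\label{eq:S}
S^A_t[b^1,\dots,b^n]v:=\int_{a_0+\dots+a_n=t}P^A_{a_0}\,b^1\!\cdot\!\nabla P^A_{a_1}\cdots b^{n-1}\!\cdot\!\nabla P^A_{a_{n-1}}\,b^n\!\cdot\!P^A_{a_n}v\ \dif a .
\end{equation}
Here all $a_i>0$, and each operator acts on everything to its right. When all $b^i$ are equal and $v=\nabla f$, these are the terms of the perturbation series for the equation with constant coefficient $A$.

Fix an integer $M$ with $(M+1)(\alpha-1-\beta)>\alpha-1$, and let $\mD:=\{2^{-k}:k\ge0\}$. When the limits exist, we set
\begin{equation}\label{eq:Q}
S^{n,A}_t:=\lim_{m\to\infty}S^A_t[\underbrace{b_m,\dots,b_m}_{n}],\qquad
Q^A_tf:=P^A_tf+\sum_{n=1}^MS^{n,A}_t\nabla f,\qquad t\in\mD .
\end{equation}

\begin{definition}[Weak solutions]\label{def:sol}
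A weak solution of \eqref{SDE} is a pair $(X,L)$ of c\`adl\`ag adapted processes on a stochastic basis with filtration $(\cF_t)$, where $L$ is an $(\cF_t)$-L\'evy process with the given law, such that:
\begin{enumerate}
\item[(a)] for each $t$, the limit $Y_t:=\lim_m\int_0^tb_m(X_s)\dif s$ exists in $L^2$, and
$$
X_t=X_0+Y_t+\int_0^t\sigma(X_{s-})\dif L_s ;
$$
\item[(b)] there are numbers $\omega(t)$, tending to $0$ as $t\to0$, such that for all $s\ge0$, $t\in\mD$ and $f\in C_b^\infty$,
$$
\big|\mE[f(X_{s+t})\mid\cF_s]-Q_t^{\sigma(X_s)}f(X_s)\big|\le\omega(t)\,t\,\|\nabla f\|_\infty\quad\text{a.s.}
$$
\end{enumerate}
\end{definition}

\begin{remark}
Condition (a) is the notion of solution used in \cite{BC01,ABM20,HW23}. Beyond $\beta=\frac{\alpha-1}2$, Kremp and Perkowski \cite{KP25} showed that solutions of this type need not be unique in law, so a further condition is to be expected. Condition (b) is modelled on Davie's definition of solutions to rough differential equations \cite{Da08}.
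\end{remark}

At length scale $\eps$ and time scale $\eps^\alpha$, the drift has size $\eps^{\alpha-1-\beta}$ relative to the noise. So the equation is subcritical exactly when $\beta<\alpha-1$. Table \ref{tab} lists what is known in this range when nothing is assumed on $\Div b$. In its last two rows the drift must carry additional data.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.35}
\caption{Weak well-posedness without a condition on $\Div b$}\label{tab}
\begin{tabular}{c|c|c}
\toprule
& Additive & Multiplicative\\
\midrule
$0<\beta<\frac{\alpha-1}2$ & \cite{ABM20} ($d=1$), \cite{CM22,KP22} & \cite{LZ22} (isotropic), \cite{HW23}\\
$\frac{\alpha-1}2\le\beta<\frac{2(\alpha-1)}3$ & \cite{KP22,KP25} & this paper\\
$\frac{2(\alpha-1)}3\le\beta<\alpha-1$ & this paper & this paper\\
\bottomrule
\end{tabular}
\end{table}

\begin{theorem}[Weak well-posedness]\label{thm:main}
Let $\alpha\in(1,2)$, and assume {\bf (H$^b_\beta$)} with $0<\beta<(\alpha-1)\wedge\frac d2$. For $\bP$-almost every $b$, the limits \eqref{eq:Q} exist, and the following assertions hold for every $\sigma$ satisfying {\bf (H$^\sigma$)} and every initial law.
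\begin{enumerate}
\item[(i)] SDE \eqref{SDE} has a weak solution $X$, and the law of $X$ is unique.
\item[(ii)] $X^m$ converges in law to $X$ in the Skorokhod space.
\item[(iii)] $X$ is a Markov process. There is $\lambda'>0$ such that its semigroup $U_t$ satisfies, for $t\in(0,1]$,
$$
\|\nabla U_tf\|_\infty\le Ct^{-1/\alpha}\|f\|_\infty,\qquad
\|U_t^mf-U_tf\|_\infty\le C2^{-\lambda'm}\|f\|_\Lip .
$$
Here $\|f\|_\Lip:=\|f\|_\infty+\|\nabla f\|_\infty$, and $C$ may depend on the realization of $b$.
\end{enumerate}
Two choices of $\phi$ give the same solution, almost surely.
\end{theorem}

For $d\ge2$ the condition on $\beta$ is just $\beta<\alpha-1$.

Theorem \ref{thm:main} follows from a deterministic result. In Definition \ref{def:rough} we call a sequence $(b_m)$ of smooth vector fields a \emph{rough drift} if the operators \eqref{eq:S} of order $n\le M$ converge in a suitable norm. For two rough drifts, put
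$$
\mathrm{dist}:=\max_{n\le M}\ \sup_{t\in\mD,\,A\in\mM}t^{-1/\alpha}\big\|S^{n,A}_t-\widetilde S^{n,A}_t\big\|_{C_b\to C_b}.
$$

\begin{theorem}[Rough drifts and stability]\label{thm:det}
Assertions {\rm (i)--(iii)} of Theorem \ref{thm:main} hold for every rough drift, periodic or not. Moreover, there is $\theta_0>0$ such that the semigroups of two rough drifts satisfy
$$
\sup_{t\le1}\|U_tf-\widetilde U_tf\|_\infty\le C\,\mathrm{dist}^{\theta_0}\|f\|_\Lip .
$$
The constants depend on the drifts only through the parameters in Definition \ref{def:rough}.
\end{theorem}

\begin{remark}[Contributions and scope]
To our knowledge, Theorem \ref{thm:main} is the first result for multiplicative stable noise, isotropic or not, that passes $\beta=\frac{\alpha-1}2$ without a condition on $\Div b$. The exceptional null set does not depend on $\sigma$, and $\sigma$ need not be periodic. In the autonomous case, Theorem \ref{thm:det} applies to both classes of drifts in \cite{HW23}; see Proposition \ref{prop:old}.

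The evenness of $\widehat C$ is used once, to show that an effective drift has mean zero. Without it one expects a diverging counterterm. We do not treat the critical case $\beta=\alpha-1$, time-dependent coefficients, or non-periodic Gaussian fields.
\end{remark}

\subsection{Comparison with \cite{KP22} and with regularity structures}

Kremp and Perkowski \cite{KP22} solve the Kolmogorov equation by a first-order paracontrolled ansatz. This accounts for the exponent $\frac{2(\alpha-1)}3$, and it uses that the generator is a Fourier multiplier.

General theories of subcritical equations \cite{Ha14,CH16,Du21} allow expansions of any order. For additive isotropic noise, one expects them to apply to the Kolmogorov equation. However, they use pointwise kernel bounds in which each derivative improves the decay. For cylindrical noise, every derivative $\partial_1^kp_1$ of the density decays only like $|z_2|^{-1-\alpha}$ in the variable $z_2$. When $\sigma$ is not constant, these singular directions also change from point to point.

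We use only integral bounds on the heat kernel, and we treat the operators \eqref{eq:S} as the iterated integrals of a rough path. The argument has two parts.

\smallskip\noindent
\emph{The deterministic part.} The semigroup of a smooth drift agrees with $Q_t^{\sigma(x)}$ up to an error $t^{1+\zeta}$, with a constant that depends only on finitely many of the operators \eqref{eq:S}. Since $\sigma$ is frozen, only constant-coefficient objects ever have to be constructed.

\smallskip\noindent
\emph{The stochastic part.} Let $\delta\approx\alpha-1-\beta$. Chen's relation writes the operator of order $n$ as a sum, over length scales $\rho$, of about $\rho^{-\alpha}$ products of lower-order operators. Each product has size $\rho^{1+n\delta}$, which is not enough for summability. But each product acts on smooth functions like multiplication by a random field. This field has mean zero by symmetry, and the Gaussian Poincar\'e inequality gains a factor $\rho^\beta$ on averaging it. The total is $\rho^{(n-1)\delta}$, which is summable for all $n\ge2$.

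\smallskip
Several ingredients come from elsewhere. Chen's relation and the doubling argument are due to rough path theory \cite{Ly98,Da08}, and operator-valued iterated integrals appear in \cite{GT10}. Families of constant-coefficient objects indexed by a frozen coefficient were introduced by Otto and Weber \cite{OW19}. The inductive use of a spectral gap inequality in place of Feynman diagrams is due to \cite{LOTT24}; see also \cite{HS24}.

\subsection{Structure and notations}

Section \ref{sec:pre} introduces the operator norms and rough drifts. Section \ref{sec:pde} proves estimates for smooth drifts that are uniform in the rough norm. Theorem \ref{thm:det} is proved in Section \ref{sec:sde}, and Theorem \ref{thm:main} in Section \ref{sec:gauss}. The appendix contains an elementary small-time expansion.

We write $\mE$ for expectation over the noise and $\bE$ for expectation over $b$. Periodic functions are identified with functions on $\mT^d=\mR^d/\mathbb Z^d$. The symbol $\|\nabla f\|_\infty$ denotes the Lipschitz constant of $f$, and $\lesssim$ hides a constant. From now on we fix parameters
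\begin{equation}\label{eq:par}
\begin{gathered}
0<\eta<\alpha-1<\kappa<1,\qquad \delta:=\alpha-1-\eta,\\
0<\gamma<\delta,\qquad M\in\mathbb N\ \text{ with }\ (M+1)\gamma>\alpha-1 .
\end{gathered}
\end{equation}
All constants may depend on them, and on $d$, $c_0$ and the law of $L$.

\section{Preliminary}\label{sec:pre}

\subsection{Besov spaces}

Let $\cR_j$, $j\ge-1$, be the Littlewood--Paley blocks \cite{BCD11}, and let $\|w\|_{\bC^{-\theta}}:=\sup_j2^{-\theta j}\|\cR_jw\|_\infty$.

\begin{lemma}\label{lem:besov}
\begin{enumerate}
\item[(i)] Let $\theta\in(0,1)$, $\ell\in(0,1]$ and $w\in C_b^\infty$. Then $w=w_0+\Div w_1$ with $w_0,w_1\in C_b^\infty$ and
$$
\|w_0\|_\infty+\ell^{-1}\|w_1\|_\infty\lesssim\ell^{-\theta}\|w\|_{\bC^{-\theta}} .
$$
\item[(ii)] Let $w$ be a smooth periodic random field with $\|\cR_jw(x)\|_{L^r(\bP)}\le C_rB\,2^{j\eta}$ for all $x$, $j$ and $r<\infty$. Then $\big\|\|w\|_{\bC^{-\eta-\iota}}\big\|_{L^r(\bP)}\lesssim B$ for all $\iota>0$ and $r<\infty$.
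\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take $w_0=\sum_{2^j\le1/\ell}\cR_jw$ and $w_1=\sum_{2^j>1/\ell}\nabla\Delta^{-1}\cR_jw$. For (ii), use Bernstein's inequality $\|\cR_jw\|_\infty\lesssim2^{jd/r}\|\cR_jw\|_{L^r(\mT^d)}$ with $r>d/\iota$, and sum over $j$.
\end{proof}

\subsection{$\alpha$-stable processes}

Under {\bf (ND)}, $L_t$ has a smooth even density $p_t$. By \cite[Section 3]{CHZ20}, for $s\in[0,\alpha)$ and $k\ge0$,
\begin{equation}\label{eq:heat}
\int_{\mR^d}\big(1+|z|t^{-1/\alpha}\big)^s|\nabla^kp_t(z)|\dif z\lesssim t^{-k/\alpha}.
\end{equation}
We call a convolution semigroup $P_t$ \emph{admissible} if its kernel is even and satisfies \eqref{eq:heat} for $s=\eta$ and $k\le2$. The kernel may be matrix-valued. We define $S_t[b^1,\dots,b^n]$ by \eqref{eq:S} for any admissible $P$. The following device turns bounds into bounds on differences.

\begin{lemma}\label{lem:triangle}
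For $A\ne A'$ in $\mM$, the semigroups $P^A$ and
$$
P^{A,A'}_t:=\begin{pmatrix}P^A_t&(P^A_t-P^{A'}_t)/|A-A'|\\0&P^{A'}_t\end{pmatrix}
$$
are admissible, with uniform constants. The operator $S_t$ built from $P^{A,A'}$ has $(S^A_t-S^{A'}_t)/|A-A'|$ as its upper right entry.
\end{lemma}

\begin{proof}
The kernel of $P_t^A$ is $p^A_t(z)=|\det A|^{-1}p_t(A^{-1}z)$. The derivative of $\nabla^kp_t^A(z)$ with respect to $A$ is bounded by a multiple of $|\nabla^kp_t|(A^{-1}z)+|z||\nabla^{k+1}p_t|(A^{-1}z)$. Since $1+\eta<\alpha$, we may apply \eqref{eq:heat} with $s=1+\eta$. If $|A-A'|\le1/(2c_0)$, we integrate along the segment from $A$ to $A'$. Otherwise we bound the two kernels separately.

Finally, $P_t^{A,A'}$ is conjugate to $\mathrm{diag}(P_t^A,P_t^{A'})$ by a constant matrix. This gives the semigroup property and the last claim.
\end{proof}

\subsection{Dominated operators}

Let $K$ be a linear operator on $C_b^\infty$, with scalar or vector values, and let $\eps>0$. Define
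$$
\|K\|_\eps:=\inf\Big\{\int(1+|z|/\eps)^\eta\,\fm(\dif z):\ |Kv(x)|\le\int|v(x+z)|\,\fm(\dif z)\ \text{ for all }v,x\Big\},
$$
where $\fm$ ranges over finite positive measures, and
$$
\tn K_\eps:=\sum_{l,l'\in\{0,1\}}\eps^{l+l'}\|\nabla^lK\nabla^{l'}\|_\eps .
$$
Here $\nabla^lK\nabla^{l'}$ stands for the collection of all operators obtained with partial derivatives of these orders.

The norm $\|\cdot\|_\eps$ decreases in $\eps$. It is submultiplicative, as one sees by convolving the measures. It bounds the operator norm on $L^\infty$ and, if $K$ preserves periodicity, on every $L^q(\mT^d)$. Multiplication by $w$ has norm at most $\|w\|_\infty$. An admissible semigroup satisfies $\|\nabla^kP_a\|_\eps\lesssim a^{-k/\alpha}$ for $k\le 2$ and $a\le\eps^\alpha$.

\begin{lemma}\label{lem:vertex}
Let $P$ be admissible, $0<a,c\le\eps^\alpha\le1$, and $l,l'\in\{0,1\}$.
\begin{enumerate}
\item[(i)] For $\theta\in(0,1)$ and $w\in C_b^\infty$,
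$$
\|\nabla^lP_a\,w\,P_c\nabla^{l'}\|_\eps\lesssim\|w\|_{\bC^{-\theta}}(a\wedge c)^{-\theta/\alpha}a^{-l/\alpha}c^{-l'/\alpha}.
$$
\item[(ii)] Let $G$ be an operator, and let $g=G1$ be the matrix field such that $Gv=gv$ for constant $v$. For every $\rho>0$,
$$
\|\nabla^lP_a(G-g)P_c\nabla^{l'}\|_\eps\lesssim\rho^\eta\|G\|_\rho\,c^{-\eta/\alpha}a^{-l/\alpha}c^{-l'/\alpha}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply Lemma \ref{lem:besov}(i) with $\ell=(a\wedge c)^{1/\alpha}$. As an operator, $\Div w_1$ equals $\sum_i(\partial_i\circ w_1^i-w_1^i\circ\partial_i)$. The extra derivative falls on $P_a$ or on $P_c$, and costs at most $C\ell^{-1}$.

(ii) If $\fm$ dominates $G$, then applying the domination to $v-v(x)$ gives
$$
|(G-g)v(x)|\le\int|v(x+z)-v(x)|\,\fm(\dif z).
$$
Let $\ell=c^{1/\alpha}$, and let $k$ be the kernel of $P_c\nabla^{l'}$. It follows that $(G-g)P_c\nabla^{l'}$ is dominated by the measure with density $y\mapsto\int|k(z-y)-k(-y)|\,\fm(\dif z)$. We claim that
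$$
\int|k(z-y)-k(-y)|(1+|y|/\eps)^\eta\dif y\lesssim\ell^{-l'}(|z|/\ell)^\eta .
$$
For $|z|\le\ell$ this follows from the mean value theorem and \eqref{eq:heat}. For $|z|>\ell$ we bound the two terms separately. Since $|z|^\eta\le\rho^\eta(1+|z|/\rho)^\eta$, the result follows.
\end{proof}

\subsection{Iterated integrals and rough drifts}

We call $w=(b^1,\dots,b^n)$, with $b^i\in C_b^\infty(\mR^d;\mR^d)$, a \emph{word}. We write $w_{\le j}$ and $w_{>j}$ for its first $j$ and last $n-j$ letters. Splitting the integral \eqref{eq:S} according to the gap $a_j$ that contains the time $s$ gives Chen's relation
\begin{equation}\label{eq:chen}
S_{s+t}[w]=P_sS_t[w]+S_s[w]P_t+\sum_{j=1}^{n-1}S_s[w_{\le j}]\,\nabla S_t[w_{>j}].
\end{equation}
Each gradient in \eqref{eq:S} costs an integrable factor $a_i^{-1/\alpha}$. So we also have the crude bound
\begin{equation}\label{eq:crude}
\tn{S_t[w]}_{t^{1/\alpha}}\lesssim t^{1+(n-1)(1-1/\alpha)}\prod_i\|b^i\|_\infty .
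\end{equation}
With Lemma \ref{lem:triangle}, this shows that $S_t^A[w]$ is continuous in $A$ and in $w$. The operators $S_t[w]$ have integrable kernels, so bounds proved on $C_b^\infty$ extend to bounded measurable inputs by mollification.

With $\eps=t^{1/\alpha}$, define
$$
\dn w:=\sup_{t\in\mD}\ \eps^{-1-n\gamma}\Big(\sup_{A\in\mM}\tn{S_t^A[w]}_\eps+\sup_{A\ne A'\in\mM}\frac{\tn{S^A_t[w]-S^{A'}_t[w]}_\eps}{|A-A'|^\kappa}\Big).
$$

\begin{definition}[Rough drifts]\label{def:rough}
Let $(b_m)_{m\ge0}$ be a sequence in $C_b^\infty(\mR^d;\mR^d)$, and put $\Delta_0:=b_0$ and $\Delta_j:=b_j-b_{j-1}$. We call $(b_m)$ a rough drift if, for some $\Lambda,\lambda>0$,
$$
\dn{\Delta_{j_1},\dots,\Delta_{j_n}}\le\Lambda\,2^{-\lambda(j_1+\dots+j_n)}\qquad\text{for all }n\le M\text{ and }j_1,\dots,j_n\ge0 .
$$
\end{definition}

By multilinearity, all words of length at most $M$ in the letters $b_m$ then have uniformly bounded norm. If one letter is replaced by $b_{m'}-b_m$ with $m'\ge m$, the norm is $O(2^{-\lambda m})$. In particular the limits \eqref{eq:Q} exist, with error $O(2^{-\lambda m}t^{1/\alpha})$ in the operator norm on $C_b$.

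The next proposition is not needed for our theorems. It places the drifts of \cite{HW23} in this framework.

\begin{proposition}\label{prop:old}
Let $b\in\bC^{-\beta}$. Suppose that $\beta<\frac{\alpha-1}2$, or that $\beta<\alpha-1$ and $\Div b\in\bC^{-\beta}$. Then $(b*\phi_m)$ is a rough drift for a suitable choice of \eqref{eq:par}.
\end{proposition}

\begin{proof}
Take $\eta$ slightly larger than $\beta$, so that $\|\Delta_j\|_{\bC^{-\eta}}\lesssim2^{-j(\eta-\beta)}$. In the second case the same bound holds for $\Div\Delta_j$. By Lemma \ref{lem:triangle}, it is enough to bound $\tn{S_t}_\eps$ for admissible $P$.

In the first case we may take $M=1$, and Lemma \ref{lem:vertex}(i) gives the result. In the second case, apply that lemma to $u\cdot\nabla$ if $a\le c$, and to $\Div\circ\,u-\Div u$ if $c<a$. For a vector field $u$, this yields
$$
\|P_a\,u\cdot\nabla P_c\|_\eps\lesssim\big(\|u\|_{\bC^{-\eta}}+\|\Div u\|_{\bC^{-\eta}}\big)a^{-\eta/\alpha}c^{-1/\alpha}.
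$$
Cut each $a_i$ in \eqref{eq:S} in half. Use this bound on the first $n-1$ letters, and Lemma \ref{lem:vertex}(i) on the last one. Each $a_i$ then carries a singularity of order at most $(1+\eta)/\alpha<1$. Integration gives the power $\eps^{1+n\delta}$.
\end{proof}

\section{Nonlocal equations with smooth drifts: uniform estimates}\label{sec:pde}

In this section $b,h\in C_b^\infty(\mR^d;\mR^d)$ are deterministic. We write $b^{(n)}$ for the word with $n$ letters $b$, and assume
\begin{equation}\label{eq:Lambda}
\dn{b^{(n)}}+\dn{b^{(n-1)},h}\le\Lambda,\qquad1\le n\le M .
\end{equation}
\emph{Unless stated otherwise, constants depend on $b$ and $h$ only through $\Lambda$.}

Let $X$ solve \eqref{SDE}, and let $U_t$ be its semigroup. Fix a unit vector $e$. For a Lipschitz function $f$, possibly unbounded, put $|f|_*:=1+\|\nabla f\|_\infty$ and
$$
V_tf:=U_tf+\int_0^tU_s(h\cdot e)\dif s,\qquad
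R_t^Af:=P_t^Af+\sum_{n=1}^M\big(S^A_t[b^{(n)}]\nabla f+S_t^A[b^{(n-1)},h]e\big).
$$
Thus $V_t$ is the solution map of the Kolmogorov equation with source $h\cdot e$. It satisfies $V_tV_t=V_{2t}$ and $V_tf-V_tf'=U_t(f-f')$. When $h=0$ we write $Q^A_t$ for $R^A_t$.

\subsection{Local expansion}

\begin{lemma}\label{lem:R}
Let $t\in\mD$, $\eps=t^{1/\alpha}$ and $A,A'\in\mM$. Put $Ef:=R^A_tR^A_tf-R^A_{2t}f$. Then
\begin{align}
|R_t^Af|_*&\le(1+C\eps^\gamma)|f|_*,\label{eq:R1}\\
\|R_t^Af-R_t^{A'}f\|_\infty&\lesssim\eps|A-A'|^\kappa|f|_*,\label{eq:R2}\\
\|Ef\|_\infty+\eps\|\nabla Ef\|_\infty&\lesssim\eps^{1+(M+1)\gamma}|f|_*.\label{eq:R3}
\end{align}
\end{lemma}

\begin{proof}
We have $\|\nabla P_t^Af\|_\infty\le\|\nabla f\|_\infty$ and $\|P_t^Af-P_t^{A'}f\|_\infty\le|A-A'|\,\mE|L_t|\,\|\nabla f\|_\infty$. Together with \eqref{eq:Lambda}, these give \eqref{eq:R1} and \eqref{eq:R2}. By \eqref{eq:chen} and $P_t^Ae=e$,
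$$
Ef=\sum_{j,l\le M,\ j+l>M}S^A_t[b^{(j)}]\,\nabla\big(S^A_t[b^{(l)}]\nabla f+S^A_t[b^{(l-1)},h]e\big).
$$
Now \eqref{eq:R3} follows from \eqref{eq:Lambda}.
\end{proof}

Define $\zeta$ by $\alpha(1+\zeta)=1+\min\{\kappa,(M+1)\gamma\}$. By \eqref{eq:par}, $0<\zeta<1/\alpha$. Put
$$
N(t):=\sup_{x,f}\frac{|V_tf(x)-R_t^{\sigma(x)}f(x)|}{|f|_*}.
$$
The following qualitative fact is proved in the appendix.

\begin{lemma}\label{lem:small}
$N(t)$ is finite for $t\le1$, and $N(t)/t\to0$ as $t\to0$, at a speed that may depend on $b$ and $h$.
\end{lemma}

\begin{theorem}\label{thm:local}
For $t\in\mD$ we have $N(t)\lesssim t^{1+\zeta}$. In particular,
\begin{equation}\label{eq:local}
|U_tf(x)-Q_t^{\sigma(x)}f(x)|\lesssim t^{1+\zeta}\|\nabla f\|_\infty .
\end{equation}
\end{theorem}

\begin{proof}
Replacing $f$ by $sf$ and letting $s\to\infty$ shows that the left side of \eqref{eq:local} is at most $N(t)\|\nabla f\|_\infty$. So the second claim follows from the first.

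\smallskip\noindent
{\bf (Step 1)} Let $t\in\mD$, $t\le\frac12$ and $\eps=t^{1/\alpha}$. Fix $x$, and put $A=\sigma(x)$. Taking $f=|\cdot-x|$ in the bound just noted gives
\begin{equation}\label{eq:move}
U_t(|\cdot-x|)(x)\le C\eps+N(t).
\end{equation}
By Jensen's inequality, $U_t(|\cdot-x|^\kappa)(x)\lesssim\eps^\kappa+\eps^{\kappa-1}N(t)$. By \eqref{eq:R2} and {\bf (H$^\sigma$)}, for all $y$,
$$
|V_tf-R_t^Af|(y)\le\big(N(t)+C\eps|y-x|^\kappa\big)|f|_* .
$$
Since $U_t$ is a Markov kernel, we obtain
$$
|U_t(V_tf-R_t^Af)(x)|\le\big((1+C\eps^\kappa)N(t)+C\eps^{1+\kappa}\big)|f|_* .
$$

\noindent
{\bf (Step 2)} We have the identity
$$
V_{2t}f-R^A_{2t}f=U_t(V_tf-R_t^Af)+\big(V_t(R_t^Af)-R_t^A(R_t^Af)\big)+Ef .
$$
Evaluate it at $x$. Step 1 bounds the first term. By \eqref{eq:R1}, the second is at most $(1+C\eps^\gamma)N(t)|f|_*$. The third is bounded by \eqref{eq:R3}. As $\kappa>\gamma$, we get
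$$
\frac{N(2t)}{2t}\le(1+Ct^{\gamma/\alpha})\frac{N(t)}t+Ct^\zeta .
$$
The product of the factors $1+Ct^{\gamma/\alpha}$ over $t\in\mD$ is finite. Iterating $k$ times therefore gives
$$
\frac{N(t)}t\lesssim\frac{N(2^{-k}t)}{2^{-k}t}+t^\zeta,\qquad t\in\mD .
$$
Let $k\to\infty$ and use Lemma \ref{lem:small}.
\end{proof}

\begin{corollary}\label{cor:mom}
Let $\vartheta:=(1+\gamma)/\alpha>\frac12$. For any initial law, $0\le t-s\le1$ and $r\in[2,\infty)$,
$$
\mE\big[|X_t-X_s|\,\big|\,\cF_s\big]\lesssim(t-s)^{1/\alpha},\qquad
\Big\|\int_s^th(X_u)\dif u\Big\|_{L^r}\lesssim(t-s)^\vartheta .
$$
\end{corollary}

\begin{proof}
Put $\Xi_{s,t}:=\mE[\int_s^th(X_u)\dif u\,|\,\cF_s]$. Suppose first that $t-s\in\mD$. Then the first bound follows from \eqref{eq:move}, and Theorem \ref{thm:local} with $f=0$ gives $|\Xi_{s,t}|\lesssim(t-s)^\vartheta$. Both bounds extend to general $t-s$ by its binary expansion and the Markov property.

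The rest is the stochastic sewing argument of \cite{Le20}. Let $\Sigma_k$ be the sum of $\Xi$ over the $2^k$ equal subintervals of $[s,t]$. Since $h$ is bounded, $\Sigma_k\to\int_s^th(X_u)\dif u$ in $L^2$. The increment $\Sigma_{k+1}-\Sigma_k$ is a sum of $2^k$ martingale differences, each bounded by $C2^{-k\vartheta}(t-s)^\vartheta$. By Burkholder's inequality, its $L^r$ norm is $O(2^{k/2-k\vartheta}(t-s)^\vartheta)$. This is summable in $k$.
\end{proof}

\subsection{Gradient estimate}

\begin{theorem}\label{thm:grad}
For bounded Lipschitz $f$ and $t\in(0,1]$, we have $\|\nabla U_tf\|_\infty\lesssim t^{-1/\alpha}\|f\|_\infty$.
\end{theorem}

\begin{proof}
Put $u_t:=U_tf$. Since $b$ and $\sigma$ are Lipschitz, the solutions started at $x$ and $y$ satisfy $\mE|X_t^x-X_t^y|\le C_b|x-y|$ for $t\le1$. Hence
$$
H:=\sup_{t\le1}t^{1/\alpha}\|\nabla u_t\|_\infty<\infty .
$$
We must bound $H$ in terms of $\Lambda$.

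\smallskip\noindent
{\bf (Step 1)} Fix $x$, and put $A=\sigma(x)$. Note that $|\sigma(z)-A|^\kappa\lesssim|z-x|^\eta$, because $\sigma$ is bounded and Lipschitz and $\eta<\kappa$. Also $1+\eta<\alpha$. So \eqref{eq:local} and \eqref{eq:R2} give, for $s\in\mD$ and $\eps=s^{1/\alpha}$,
\begin{equation}\label{eq:weighted}
|U_sw-Q_s^Aw|(z)\lesssim\eps^{1+\eta}(1+|z-x|/\eps)^\eta\|\nabla w\|_\infty .
\end{equation}
Moreover, by \eqref{eq:Lambda},
\begin{equation}\label{eq:gradQ}
\|\nabla Q_s^A\|_\eps\le\|\nabla P_s^A\|_\eps+\sum_{n\le M}\|\nabla S^A_s[b^{(n)}]\nabla\|_\eps\lesssim\eps^{-1}.
\end{equation}

\noindent
{\bf (Step 2)} Let $\tau\in\mD$ with $\tau\le t$. Put
$$
\tau_k:=2^{-k}\tau,\qquad\eps_k:=\tau_k^{1/\alpha},\qquad v_k:=Q^A_{\tau_k}u_{t-\tau_k},\qquad H':=\sup_{t-\tau\le s\le t}\|\nabla u_s\|_\infty .
$$
With $s=\tau_{k+1}$ and $w=u_{t-\tau_k}$, we have
$$
v_{k+1}-v_k=Q^A_s(U_sw-Q^A_sw)+(Q_s^AQ_s^A-Q^A_{2s})w .
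$$
Use \eqref{eq:weighted} and \eqref{eq:gradQ} on the first term, and \eqref{eq:R3} on the second. Since $(M+1)\gamma>\eta$, we find that $|\nabla(v_{k+1}-v_k)|\lesssim\eps_k^\eta H'$ on the ball of radius $\eps_k$ about $x$. By \eqref{eq:gradQ}, we also have $\|\nabla v_0\|_\infty\lesssim\eps_0^{-1}\|f\|_\infty$.

Given $y$ with $0<|y-x|\le\eps_0$, choose $K$ with $\eps_{K+1}<|y-x|\le\eps_K$. By \eqref{eq:weighted}, $|u_t-v_K|\lesssim\eps_K^{1+\eta}H'$ at both $x$ and $y$. Summing over $k<K$ gives
$$
|u_t(x)-u_t(y)|\lesssim|x-y|\big(\tau^{-1/\alpha}\|f\|_\infty+\tau^{\eta/\alpha}H'\big).
$$
As $x$ is arbitrary, the bracket bounds $\|\nabla u_t\|_\infty$ up to a constant.

\smallskip\noindent
{\bf (Step 3)} Let $\mu\in(0,\frac12]$, and take $\tau\in\mD\cap(\mu t/2,\mu t]$. Then $H'\le(t/2)^{-1/\alpha}H$, and so
$$
H\le C\mu^{-1/\alpha}\|f\|_\infty+C\mu^{\eta/\alpha}H .
$$
Choosing $\mu$ small completes the proof.
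\end{proof}

\section{Well-posedness of SDEs with rough drifts}\label{sec:sde}

One telescoping lemma gives convergence, uniqueness and stability.

\begin{lemma}\label{lem:tele}
Let $U_t$ be a Markov semigroup with $\|\nabla U_tf\|_\infty\lesssim t^{-1/\alpha}\|f\|_\infty$ for $t\le1$. Let $Z$ be an adapted process and $\tau\in\mD$. Suppose that, for all $s\ge0$ and $f\in C_b^\infty$,
$$
\big|\mE[f(Z_{s+\tau})\mid\cF_s]-U_\tau f(Z_s)\big|\le\omega\tau\|\nabla f\|_\infty .
$$
Then, for every multiple $T\le1$ of $\tau$,
$$
\big|\mE[f(Z_{s+T})\mid\cF_s]-U_Tf(Z_s)\big|\lesssim\omega\|f\|_\Lip .
$$
\end{lemma}

\begin{proof}
By mollification, the hypothesis holds for all bounded Lipschitz $f$. Apply it to $U_{i\tau}f$ at time $s+T-(i+1)\tau$, and sum over $0\le i<T/\tau$. The total error is at most
$$
\omega\tau\Big(\|\nabla f\|_\infty+C\sum_{1\le i<T/\tau}(i\tau)^{-1/\alpha}\|f\|_\infty\Big)\lesssim\omega\|f\|_\Lip .\qedhere
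$$
\end{proof}

Now we can give the

\begin{proof}[Proof of Theorem \ref{thm:det}]
Let $(b_m)$ be a rough drift. The results of Section \ref{sec:pde} apply to $b=b_m$, with constants independent of $m$.

\smallskip\noindent
{\bf (Convergence of the semigroups)} Let $m'\ge m$, and let $D\asymp2^{-\lambda m}$ bound the distance between the operators \eqref{eq:S} for $b_m$ and $b_{m'}$. By \eqref{eq:local}, Lemma \ref{lem:tele} applies to $U^m$ and $Z=X^{m'}$, with $\omega\lesssim\tau^\zeta+D\tau^{1/\alpha-1}$. By Corollary \ref{cor:mom}, rounding $t$ down to a multiple of $\tau$ costs $C\tau^{1/\alpha}\|\nabla f\|_\infty$. Hence
\begin{equation}\label{eq:cauchy}
\sup_{t\le1}\|U_t^mf-U_t^{m'}f\|_\infty\lesssim\inf_{\tau\in\mD}\big(\tau^\zeta+D\tau^{1/\alpha-1}\big)\|f\|_\Lip\lesssim D^{\theta_0}\|f\|_\Lip,
\end{equation}
where $\theta_0:=\zeta/(\zeta+1-1/\alpha)$. (If $D\ge1$, the final bound is trivial.)

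The kernels $U_t^m(x,\cdot)$ are tight by Corollary \ref{cor:mom}. So they converge to the kernels of a Markov sem(group $U_t$. It inherits \eqref{eq:local} for $f\in C_b^\infty$, with $Q$ given by \eqref{eq:Q}. It also inherits Theorem \ref{thm:grad}. That estimate bounds the total variation distance between $U_t(x,\cdot)$ and $U_t(y,\cdot)$, so it holds for all bounded measurable $f$. This proves the two estimates in (iii).

\smallskip\noindent
{\bf (Existence)} Put $Y^m_t:=\int_0^tb_m(X^m_s)\dif s$. By Corollary \ref{cor:mom} with $h=b_m$ and Kolmogorov's criterion, $(Y^m)$ is tight in the space of continuous paths. The first bound of Corollary \ref{cor:mom} holds at stopping times, by the strong Markov property. So Aldous's criterion \cite{Ka21} shows that $(X^m,Y^m,L)$ is tight in the Skorokhod space.

Let $(X,Y,L)$ be a limit point, and let $(\cF_t)$ be its usual filtration. It has no fixed times of discontinuity. The independence of the increments of $L$ from the past passes to the limit. By \eqref{eq:cauchy}, so does the Markov property:
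$$
\mE[f(X_{s+t})\mid\cF_s]=U_tf(X_s).
$$
This identifies the law of $X$, which proves (ii). Together with \eqref{eq:local}, it also gives condition (b). By the convergence theorem for stochastic integrals \cite[Theorem 2.2]{KuP91},
$$
X_t=X_0+Y_t+\int_0^t\sigma(X_{s-})\dif L_s .
$$

It remains to identify $Y$. For $m'\ge m$, the pair $b=b_{m'}$, $h=2^{\lambda m}(b_{m'}-b_m)$ satisfies \eqref{eq:Lambda} with a uniform constant. By Corollary \ref{cor:mom},
$$
\Big\|Y^{m'}_t-\int_0^tb_m(X^{m'}_s)\dif s\Big\|_{L^2}\lesssim(1+t)2^{-\lambda m}.
$$
Let $m'\to\infty$ along the convergent subsequence. By Fatou's lemma, the same bound holds for $Y_t-\int_0^tb_m(X_s)\dif s$. This is condition (a).

\smallskip\noindent
{\bf (Uniqueness)} Let $Z$ be any weak solution. By (b) and \eqref{eq:local}, Lemma \ref{lem:tele} applies to $U$ and $Z$ with constant $\omega(\tau)+C\tau^\zeta$. Letting $\tau\to0$ gives
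$$
\mE[f(Z_{s+T})\mid\cF_s]=U_Tf(Z_s)
$$
for all dyadic rationals $T\le1$. This determines the joint law of $Z$ at dyadic times. Since $Z$ is c\`adl\`ag, it determines the law of $Z$.

\smallskip\noindent
{\bf (Stability)} Repeat the proof of \eqref{eq:cauchy} for $U$ and $\widetilde U$, with $D=\mathrm{dist}$.
\end{proof}

\section{Gaussian fields are rough drifts}\label{sec:gauss}

In this section $b$ satisfies {\bf (H$^b_\beta$)}, and the parameters \eqref{eq:par} are chosen so that
$$
\beta<\eta<(\alpha-1)\wedge\tfrac d2 .
$$
For the integer $M$ fixed in the introduction, this is possible with $\eta$ close to $\beta$ and $\gamma$ close to $\delta$.

Put $q:=d/\eta$, and let $\cH$ be the Cameron--Martin space of $b$. We use the Gaussian Poincar\'e inequality in $L^r$ \cite{Pi86}. For a continuous polynomial $F$ of $b$ and $r\in[2,\infty)$, it states that
\begin{equation}\label{eq:poincare}
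\|F-\bE F\|_{L^r(\bP)}\le C_r\Big\|\sup_{\|h\|_\cH\le1}|\partial_hF|\Big\|_{L^r(\bP)},
\end{equation}
where $\partial_h$ is the derivative in the direction $h$.

We call an even kernel $k\in C_c^\infty(\mR^d)$ \emph{normalized} if $\|k*h\|_{L^q(\mT^d)}\le\|h\|_\cH$ for all $h\in\cH$.

\subsection{Moment estimates of all orders}

\begin{theorem}\label{thm:gauss}
Let $P$ be admissible, let $k^1,\dots,k^n$ be normalized, and put $w=(k^1*b,\dots,k^n*b)$. For all $r<\infty$, $\iota>0$ and $t\in(0,1]$, with $\eps=t^{1/\alpha}$,
\begin{equation}\label{eq:claim}
\big\|\tn{S_t[w]}_\eps\big\|_{L^r(\bP)}\lesssim\eps^{1+n\delta-\iota}.
\end{equation}
The constant does not depend on $t$ or on the kernels $k^i$. It depends on $P$ only through the constant in \eqref{eq:heat}.
\end{theorem}

\begin{proof}
We argue by induction on $n$, for all $r$, $\iota$ and $t$ at once. Below, $\iota$ denotes an arbitrarily small positive number that may change from line to line. Products of random variables are estimated by H\"older's inequality. Write $b^i=k^i*b$.

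\smallskip\noindent
{\bf (Step 1: $n=1$)} Bernstein's inequality gives $\|\cR_j(k^1*h)\|_\infty\lesssim2^{jd/q}\|h\|_\cH=2^{j\eta}\|h\|_\cH$. By \eqref{eq:poincare} and Lemma \ref{lem:besov}(ii), all moments of $\|b^1\|_{\bC^{-\theta}}$ are bounded, where $\theta=\eta+\iota<\alpha-1$. We integrate the bound of Lemma \ref{lem:vertex}(i) over $a+c=t$. The singularities are integrable because $1+\theta<\alpha$. The result is
$$
\tn{S_t[b^1]}_\eps\lesssim\eps^{\alpha-\theta}\|b^1\|_{\bC^{-\theta}},
$$
and $\alpha-\theta=1+\delta-\iota$.

\smallskip\noindent
{\bf (Step 2: decomposition into scales)} Let $n\ge2$, and assume \eqref{eq:claim} for shorter words. For $\tau\le1$ and $\rho=\tau^{1/\alpha}$, put
$$
G_\tau:=\sum_{j=1}^{n-1}S_{\tau/2}[w_{\le j}]\,\nabla S_{\tau/2}[w_{>j}],\qquad g_\tau:=G_\tau1 .
$$
By the induction hypothesis,
\begin{equation}\label{eq:G}
\big\|\tn{G_\tau}_\rho\big\|_{L^r(\bP)}\lesssim\rho^{1+n\delta-\iota}.
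\end{equation}
Chen's relation \eqref{eq:chen} reads
$$
S_\tau[w]=P_{\tau/2}S_{\tau/2}[w]+S_{\tau/2}[w]P_{\tau/2}+G_\tau .
$$
Iterating it, with $\tau_k:=2^{-k}t$, we obtain
\begin{equation}\label{eq:dyadic}
S_t[w]=\sum_{k\ge0}\ \sum_{i=0}^{2^k-1}P_{i\tau_k}\,G_{\tau_k}\,P_{t-(i+1)\tau_k}.
\end{equation}
Indeed, the remainder after $k$ steps is $\sum_iP_{i\tau_k}S_{\tau_k}[w]P_{t-(i+1)\tau_k}$. For each realization of $b$ it tends to $0$ in $\tn\cdot_\eps$, by \eqref{eq:crude} and $n\ge2$.

\smallskip\noindent
{\bf (Step 3: $g_\tau$ has mean zero)} Let $Jv(x):=v(-x)$. Then $JP_a=P_aJ$ and $J\nabla=-\nabla J$. The operator $G_\tau$ contains $n$ fields and $n-1$ gradients, and the kernels $k^i$ are even. Displaying the dependence on $b$, we therefore have
$$
J\,G_\tau[b]\,J=(-1)^{n-1}G_\tau[Jb]=-G_\tau[-Jb].
$$
Applying this to constants and evaluating at $0$ gives $g_\tau[b](0)=-g_\tau[-Jb](0)$. By {\bf (H$^b_\beta$)}, the fields $b$ and $-Jb$ have the same law. Hence $\bE g_\tau(0)=0$. By stationarity, $\bE g_\tau(x)=0$ for all $x$.

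\smallskip\noindent
{\bf (Step 4: $g_\tau$ averages out)} Let $\|h\|_\cH\le1$, and put $h^i=k^i*h$. For $j<n$ and $s\le1$, differentiating \eqref{eq:S} gives
$$
\partial_hS_s[b^1,\dots,b^j]=\sum_{i=1}^j\int_0^sD^i_a\ h^i\!\cdot E^i_{s-a}\,\dif a ,
$$
where
$$
D_a^i:=S_a[b^1,\dots,b^{i-1}]\nabla,\qquad E_a^i:=\nabla S_a[b^{i+1},\dots,b^j].
$$
Each of these two operators is understood to be $P_a$ when its word is empty.

We bound $E^i$ on $L^\infty$ and $D^i$ on $L^q(\mT^d)$, using the induction hypothesis. We also use $\|h^i\|_{L^q(\mT^d)}\le1$. This gives
$$
\Big\|\sup_{\|h\|_\cH\le1}\big\|\partial_hS_s[b^1,\dots,b^j]\big\|_{L^\infty(\mT^d)\to L^q(\mT^d)}\Big\|_{L^r(\bP)}\lesssim s^{1+((j-1)\delta-\iota)/\alpha}.
$$
The same bound holds for any $j$ consecutive letters of $w$. Next, with all times equal to $\tau/2$,
$$
\partial_hg_\tau=\sum_{j=1}^{n-1}\Big\{\big(\partial_hS[w_{\le j}]\big)\big(\nabla S[w_{>j}]\big)1+\big(S[w_{\le j}]\nabla\big)\big(\partial_hS[w_{>j}]\big)1\Big\}.
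$$
We bound $\nabla S[w_{>j}]$ on $L^\infty$ and $S[w_{\le j}]\nabla$ on $L^q(\mT^d)$. Since $\alpha=1+\delta+\eta$, we get
$$
\Big\|\sup_{\|h\|_\cH\le1}\|\partial_hg_\tau\|_{L^q(\mT^d)}\Big\|_{L^r(\bP)}\lesssim\rho^{\alpha+(n-1)\delta-\iota}=\rho^{1+n\delta+\eta-\iota}.
$$
Now apply \eqref{eq:poincare} to $F=\cR_jg_\tau(x)$. It has mean zero by Step 3, and $|\partial_hF|\lesssim2^{j\eta}\|\partial_hg_\tau\|_{L^q(\mT^d)}$. Lemma \ref{lem:besov}(ii) then yields, with $\theta=\eta+\iota<\alpha-1$,
\begin{equation}\label{eq:g}
\big\|\|g_\tau\|_{\bC^{-\theta}}\big\|_{L^r(\bP)}\lesssim\rho^{1+n\delta+\eta-\iota}.
\end{equation}

\noindent
{\bf (Step 5: summation)} Fix $k$ in \eqref{eq:dyadic}, and put
$$
\tau=\tau_k,\qquad\rho=\tau^{1/\alpha},\qquad a=i\tau,\qquad c=t-(i+1)\tau .
$$
The term $k=0$ is bounded by \eqref{eq:G}. Let $k\ge1$.

If $i=0$, then $c\ge t/2$. The left derivative falls on $G_\tau$ and the right one on $P_c$, so
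$$
\tn{G_\tau P_c}_\eps\lesssim(\eps/\rho)\tn{G_\tau}_\rho .
$$
The case $i=2^k-1$ is symmetric. By \eqref{eq:G}, these two terms contribute $O(\eps\rho^{n\delta-\iota})$ in $L^r(\bP)$.

For the remaining $i$, write $G_\tau=g_\tau+(G_\tau-g_\tau)$. Apply Lemma \ref{lem:vertex}(i) and \eqref{eq:g} to the first part, and Lemma \ref{lem:vertex}(ii) and \eqref{eq:G} to the second. This gives
$$
\big\|\|\nabla^lP_aG_\tau P_c\nabla^{l'}\|_\eps\big\|_{L^r(\bP)}\lesssim\rho^{1+n\delta+\eta-\iota}(a\wedge c)^{-\theta/\alpha}a^{-l/\alpha}c^{-l'/\alpha}.
$$
We have $a\vee c\ge t/4$ and $1+\theta<\alpha$. Therefore
$$
\sum_{i=1}^{2^k-2}(a\wedge c)^{-\theta/\alpha}a^{-l/\alpha}c^{-l'/\alpha}\lesssim2^k\eps^{-\theta-l-l'}=(\eps/\rho)^\alpha\eps^{-\theta-l-l'}.
$$
So these terms contribute to $\tn{S_t[w]}_\eps$ at most a multiple of
$$
\rho^{1+n\delta+\eta-\alpha-\iota}\,\eps^{\alpha-\theta}=\rho^{(n-1)\delta-\iota}\,\eps^{1+\delta-\iota}.
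$$
Since $n\ge2$ and $\rho=2^{-k/\alpha}\eps$, both contributions are summable in $k$. Their sum is $O(\eps^{1+n\delta-\iota})$, which completes the induction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By {\bf (H$^b_\beta$)}, we have $\|h\|_{H^{d/2-\beta}(\mT^d)}\lesssim\|h\|_\cH$. Since $0<\eta<d/2$, the space $H^{d/2-\eta}(\mT^d)$ embeds in $L^q(\mT^d)$.

Put $\lambda_0:=\eta-\beta\in(0,1)$ and $\phi_{-1}:=0$. The Fourier transform of $\phi_j-\phi_{j-1}$ is bounded by $C2^{-\lambda_0j}(1+|\xi|)^{\lambda_0}$. Hence $2^{\lambda_0j}(\phi_j-\phi_{j-1})$ is normalized, up to a fixed constant factor.

Let $w=(\Delta_{j_1},\dots,\Delta_{j_n})$ with $n\le M$, and put $|\mathbf j|=j_1+\dots+j_n$. Apply Theorem \ref{thm:gauss} to the semigroups of Lemma \ref{lem:triangle}. For all $r<\infty$,
$$
\big\|\tn{S^A_t[w]}_\eps\big\|_{L^r(\bP)}+\frac{\big\|\tn{S^A_t[w]-S^{A'}_t[w]}_\eps\big\|_{L^r(\bP)}}{|A-A'|}\lesssim2^{-\lambda_0|\mathbf j|}\eps^{1+n\delta-\iota}.
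$$
This also holds with $2c_0$ in place of $c_0$, and so on finitely many cubes that cover $\mM$. The map $A\mapsto S^A_t[w]$ is continuous. Kolmogorov's continuity criterion, with $r$ large, therefore gives the same moment bound for its supremum and for its $\kappa$-H\"older seminorm on $\mM$. Take $\iota<\delta-\gamma$ and sum over $t\in\mD$. We obtain
\begin{equation}\label{eq:final}
\bE\dn{\Delta_{j_1},\dots,\Delta_{j_n}}\lesssim2^{-\lambda_0|\mathbf j|}.
\end{equation}

For $\lambda<\lambda_0$, the sum $\sum_{\mathbf j}2^{\lambda|\mathbf j|}\dn{\Delta_{j_1},\dots,\Delta_{j_n}}$ has finite expectation, and so is almost surely finite. Thus $(b_m)$ is almost surely a rough drift, simultaneously for all integers $c_0$. This event does not involve $\sigma$. Theorem \ref{thm:det} now gives (i)--(iii).

Finally, let $\phi'$ be a second mollifier. The kernels $\phi_m$, $\phi_m'$ and $2^{\lambda_0m}(\phi_m-\phi'_m)$ are normalized up to a constant factor. Replace the letters $b*\phi_m$ by $b*\phi_m'$ one at a time. The proof of \eqref{eq:final} shows that each replacement changes the operators by $O(2^{-\lambda_0m})$ in $L^1(\bP)$. So the limits \eqref{eq:Q} agree almost surely. By the stability estimate, the two semigroups agree as well. \qed

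\appendix

\section{Proof of Lemma \ref{lem:small}}

Here constants may depend on $b$ and $h$. Let $X_0=x$, $A=\sigma(x)$, $t\le1$ and $\eps=t^{1/\alpha}$.

\smallskip\noindent
{\bf (Step 1)} Let $H$ be a bounded predictable process. Split the jumps of $L$ at size $\eps$. By symmetry, the large jumps need no compensation. Estimating the small jumps in $L^2$ and the large ones in $L^1$ gives
$$
\mE\Big|\int_0^tH_s\dif L_s\Big|\lesssim\Big(\eps^{2-\alpha}\int_0^t\mE|H_s|^2\dif s\Big)^{1/2}+\eps^{1-\alpha}\int_0^t\mE|H_s|\dif s .
$$
With $H_s=\sigma(X_{s-})$, this shows that $\mE|X_t-x|\lesssim\eps$. It\^o's formula gives $\mE(|X_t-x|^2\wedge1)\lesssim t$. Now take $H_s=\sigma(X_{s-})-A$, so that $|H_s|\lesssim|X_{s-}-x|\wedge1$. We obtain
$$
\mE|X_t-x-tb(x)-AL_t|\lesssim t\eps+\eps t^{1/2}+\eps^2=o(t),
$$
because $\alpha<2$. Moreover, $\|\nabla^2P_t^Af\|_\infty\lesssim\eps^{-1}\|\nabla f\|_\infty$, and $t^2/\eps=o(t)$ because $\alpha>1$. A Taylor expansion of $P^A_tf$ at $x$ therefore gives
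$$
V_tf(x)=P_t^Af(x)+t\,b(x)\cdot\nabla P_t^Af(x)+t\,h(x)\cdot e+o(t)|f|_*,
$$
uniformly in $x$ and $f$.

\smallskip\noindent
{\bf (Step 2)} By \eqref{eq:crude}, the terms with $n\ge2$ in $R_t^Af$ are $o(t)|f|_*$. In the terms with $n=1$, replace $b(\cdot)$ and $h(\cdot)$ by their values at $x$. The error is $O(t\eps)|f|_*$, and what remains is $t\,b(x)\cdot\nabla P_t^Af(x)+t\,h(x)\cdot e$.

So $R_t^Af(x)$ has the same expansion as $V_tf(x)$. All the error terms are bounded by $C|f|_*$ for $t\le1$, and the lemma follows. \qed

\end{document}
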